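\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L_\eps}
\newcommand{\ee}{\mathbf e}
\newcommand{\tb}{\tilde b}
\newcommand{\tY}{\tilde Y}
\newcommand{\bV}{\bar V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Law of the Exit Point through a Characteristic Boundary: Cycling in Arbitrary Dimension}
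\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $O$ be the basin of a stable equilibrium or limit cycle of a flow in $\R^d$, perturbed by a small Brownian or Poissonian noise. Large deviations locate the exit point from $O$ only up to an invariant subset of $\partial O$. We determine its law inside that subset, in every dimension, when the boundary is smooth and normally repelling and carries otherwise arbitrary dynamics. If the optimal trajectory is unique and nondegenerate, the exit point is asymptotically the point of that trajectory where the remaining action equals $\eps$ times a standard exponential variable. Hence the limit laws form a homeomorphic copy of the $\omega$-limit set of the optimal trajectory, and the exit law converges exactly when this set is an equilibrium. Day's planar cycling is the simplest case. Quasiperiodic and chaotic cycling also occur.
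\end{abstract}

\noindent{\bf AMS subject classification:} 60F10, 60H10, 60J27, 37D10.

\noindent{\bf Keywords:} Exit problem, characteristic boundary, cycling, Gumbel law, Poisson process.

\section{Introduction}

Let $X=X^\eps$ be a process in $\R^d$, $d\ge2$, which solves one of the equations
\begin{align}
X_t&=z+\int_0^tb(X_s)ds+\sqrt\eps\int_0^t\sigma(X_s)dB_s,\tag{D}\\
X_t&=z+\eps\sum_{j=1}^nh_j\,\Pi_j\Big(\frac1\eps\int_0^t\beta_j(X_s)ds\Big).\tag{P}
\end{align}
Here $B$ is a Brownian motion and the $\Pi_j$ are independent standard Poisson processes. In case (P) we put $b=\sum_j\beta_jh_j$. On bounded time intervals, $X$ converges as $\eps\to0$ to the flow $Y_t(z)$ of the ODE $\dot z=b(z)$.

Let $O$ be the basin of an attractor $\A$ of this flow. Its boundary is made of trajectories, and is therefore called characteristic. We want to find the law $\mu_\eps$ of $X_\tau$, where
\[\tau=\inf\{t\ge0:X_t\notin O\}.\]

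The large deviations of $\mu_\eps$ were studied by Day \cite{Day90a} for (D), and by Pardoux and Samegni-Kepgnou \cite{PS} for (P). The exit point concentrates where the quasipotential of \cite{FW} is minimal on $\partial O$. This settles the question if there is only one such point. But the set of minimizers is carried into itself by the flow. It may be a periodic orbit, a torus or a chaotic set, and large deviations do not distinguish between its points.

For a planar diffusion in a domain bounded by a repelling cycle, Matkowsky and Schuss \cite{MatS} predicted a limiting density. Day \cite{Day90b,Day92,Day94} discovered that in general there is no limit: $\mu_\eps$ turns around the cycle, periodically in $\log\eps$. He called this \emph{cycling}. See also the formal analysis of Maier and Stein \cite{MS96}. The sharpest theorem that we know is that of Berglund and Gentz \cite{BG}. It is again planar, and identifies the rotating profile as a periodized Gumbel law. To our knowledge the problem has remained open in dimension $d\ge3$, for every recurrent boundary dynamics more complicated than a cycle, and for (P) even in the plane.

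We solve it for smooth, normally repelling boundaries. An optimal trajectory $\psi$ from $\A$ to $\partial O$ approaches the boundary without reaching it. Let $\psi[u]$ be the point of $\psi$ from which the remaining action is $u$. If $\psi$ is unique and nondegenerate, we prove that for bounded continuous $f$,
\begin{equation}\label{law}
\EE_zf(X_\tau)=\EE f\big(\psi[\eps\ee]\big)+o(1),
\end{equation}
where $\ee$ is a standard exponential variable. Without uniqueness or nondegeneracy, $\mu_\eps$ is asymptotically a mixture of laws of this form. We do not treat fractal boundaries, nor the finer scales seen near a boundary equilibrium \cite{MS97}.

We start from two ideas used in \cite{PS}. The first, which comes from \cite{FW,Day90a}, is to cut the path into excursions from the attractor and to study only the one that exits. The second is that the adjoint variable in Pontryagin's principle satisfies $|\dot p|\le C|p|$, so that it cannot vanish in finite time. In \cite{PS} this serves to show that the exit takes place at an equilibrium. Here we make it quantitative at both ends of the optimal trajectory. Near the boundary, we divide $p$ by powers of the distance to $\partial O$ and obtain a regular system, whose invariant manifold yields an exact change of measure. Near the attractor, we obtain bounds much more precise than a large deviation principle. These are needed because the exit takes a time of order $\log(1/\eps)$, during which a chaotic flow multiplies errors by a power of $1/\eps$.

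The boundary coordinate $\varphi$ of Section \ref{s:tilt} has predecessors in \cite{ML,MatS,Day92}. The one-dimensional Gumbel limit behind Lemma \ref{l:local} is due to Day \cite{Day90b}, see also Bakhtin \cite{Bak}.

Section \ref{s:not} states the assumptions. Section \ref{s:tilt} constructs the change of measure, and Section \ref{s:lem} contains the estimates. The main result is proved in Section \ref{s:main}. In Section \ref{s:app} we show that its hypotheses hold for a dense set of diffusion matrices, and we apply it to periodic, quasiperiodic and chaotic boundaries.

\section{Notation and standing assumptions}\label{s:not}

The coefficients are smooth and bounded, with bounded derivatives. In case (D), $a=\sigma\sigma^\top$ is uniformly positive definite. In case (P), $\inf\beta_j>0$, every vector is a nonnegative combination of the $h_j$, and we put $a=\sum_j\beta_jh_jh_j^\top$. These global bounds are only a convenience, since the proofs take place in a compact set. The letters $c,C$ denote positive constants independent of $\eps$, which is always assumed small. We write $\ell=\log(1/\eps)$, and set $X_\tau=X_0$ if $\tau=\infty$.

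The Hamiltonians of (D) and (P) are respectively
\[H(z,p)=\la b,p\ra+\tfrac12\la p,ap\ra,\qquad H(z,p)=\sum_j\beta_j(z)\big(e^{\la p,h_j\ra}-1\big).\]
At $p=0$ we have $H=0$, $H_p=b$ and $H_{pp}=a$. In both cases $H_{pp}>0$ and $H$ is superlinear in $p$. So its Legendre transform $L(z,u)$ is smooth and nonnegative, and vanishes only at $u=b(z)$. Moreover
\begin{gather}
L(z,u)\ge\la p,u\ra-H(z,p),\quad\text{with equality iff }u=H_p(z,p),\label{fenchel}\\
L(z,H_p(z,p))=\int_0^1s\la p,H_{pp}(z,sp)p\ra ds.\label{Lp}
\end{gather}
Let $\LL$ be the generator of $X$. For $f\in C^2$, Taylor's formula gives, locally uniformly,
\begin{equation}\label{gen}
e^{-f/\eps}\LL e^{f/\eps}=\eps^{-1}H(z,\nabla f)+\tfrac12\tr\big(H_{pp}(z,\nabla f)\nabla^2f\big)+o(1).
\end{equation}
The last two terms are bounded in terms of the first two derivatives of $f$ within distance $C\eps$ of $z$.

The action of an absolutely continuous path is $\int L(\psi_t,\dot\psi_t)dt$. For $z\in O$, let $V(z)$ be the infimum of the actions of the paths in $O$ from $\A$ to $z$. This function is locally Lipschitz. The cost of leaving $O$ is
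\[\bV=\sup_K\inf_{O\setminus K}V,\]
where $K$ runs over the compact subsets of $O$. Thus $\{V\le s\}$ is compact for $s<\bV$.

\begin{assumption}\label{ass}
\begin{enumerate}
\item $\A$ is a hyperbolic attracting equilibrium or periodic orbit.
\item $\partial O$ contains a compact $C^4$ hypersurface $M$, with a possibly empty boundary. The field $b$ is tangent to $M$ and points strictly inward along $\partial M$. There are $C^4$ tubular coordinates $(x,y)\in(-x_0,x_0)\times M$ in which $M$ is $\{x=0\}$ and $O$ is $\{x>0\}$.
\item $M$ is normally repelling. That is, with
\[\lambda(y)=\partial_x\la b,\nabla x\ra(0,y),\quad J_t(y)=\exp\int_0^t\lambda(Y_sy)ds,\quad\Lambda_t(y)=\|DY_t(y)|_{T_yM}\|,\]
there is $c_*>0$ such that $1+\Lambda_t(y)\le Ce^{-c_*t}J_t(y)$ for $y\in M$ and $t\ge0$.
\item For some $v_0>0$, the closure $\mathcal V$ of $\{V\le\bV+v_0\}$ is a compact subset of $O\cup(M\setminus\partial M)$.
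\end{enumerate}
\end{assumption}

These conditions are in force throughout. Condition 3 is normal hyperbolicity: the flow may expand $M$, but more slowly than it repels from $M$. Contraction inside $M$ is not restricted. Without such a condition, the formal analysis in \cite{MS92} indicates that the exit path may leave the optimal one. Condition 4 says that $M$ contains the cheapest part of the boundary. It is automatic if $O$ is bounded and $M=\partial O$.

By the converse Lyapunov theorem \cite{Wil}, there is a smooth proper function $W:O\to[0,\infty)$ which vanishes exactly on $\A$ and satisfies $\la b,\nabla W\ra<0$ elsewhere. On any compact subset of $O\setminus\A$ we then have, for small $\kappa>0$,
\begin{equation}\label{lyap}
H(z,\kappa\nabla W)\le-c\kappa,\qquad\text{hence}\qquad L(z,u)\ge\kappa\la\nabla W,u\ra+c\kappa.
\end{equation}
It follows that $V>0$ outside $\A$ and that $\bV>0$. Condition 2 gives $\bV<\infty$.

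\begin{definition}
An optimal trajectory is a path $\psi:\R\to O$ of action $\bV$ which approaches $\A$ as $t\to-\infty$ and $M$ as $t\to+\infty$. Uniqueness is understood up to translation in time.
\end{definition}

Finally, we fix a $C^4$ function $\chi:M\to[0,3]$, equal to $3$ on $\partial M$ and to $0$ near $\mathcal V\cap M$. We take it to be a nonincreasing function of a defining function of $\partial M$, supported in a collar in which $b$ points inward, with $d\chi\ne0$ where $\chi>0$. If $\partial M=\emptyset$, then $\chi=0$. We extend it by $\chi(x,y)=\chi(y)$.

\section{The cost of reaching the boundary and the tilted process}\label{s:tilt}

We need Fenichel's persistence theorem \cite[Theorem 1]{Fen}, stated with time reversed.

\begin{theorem}\label{t:fen}
Let a $C^1$ vector field be tangent to a compact $C^1$ manifold $\mathcal S$ and point strictly inward along $\partial\mathcal S$. Let $A_t$ and $A_t^\perp$ be the maps induced by the linearized flow on the tangent and normal bundles. Assume that $\|(A^\perp_t)^{-1}\|(1+\|A_t\|)\le Ce^{-ct}$ on $\mathcal S$ for $t\ge0$. Then every sufficiently $C^1$-close vector field is tangent to a $C^1$ manifold which is $C^1$-close to $\mathcal S$.
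\end{theorem}

For $y\in M$, define
\begin{equation}\label{u0}
\alpha(y)=\la\nabla x,a\nabla x\ra(0,y),\qquad u_0(y)=\int_0^\infty\alpha(Y_ty)J_t(y)^{-2}dt.
\end{equation}

\begin{proposition}\label{p:U}
Near $\{x=0,\chi\le1\}$ there is a $C^2$ function $\varphi$, equal to $x$ times a positive $C^1$ function, with the following properties. Put
\[U=\varphi^2/2,\qquad\tb=H_p(\cdot,-\nabla U),\qquad N=\{|\varphi|<r_0,\ \chi<1\},\]
and let $\tY_t$ be the flow of $\tb$. If $r_0$ is small, then on a neighborhood of $\bar N$:
\begin{description}
\item[a)] $H(z,-\nabla U)=0$, $\la b,\nabla U\ra\ge c\varphi^2$, and $\la\tb,\nabla\varphi\ra=-\gamma\varphi$ for a positive $C^1$ function $\gamma$. On $M$ we have $\tb=b$ and $\gamma=\frac12\la\nabla\varphi,a\nabla\varphi\ra=\alpha/(2u_0)$.
\item[b)] Both $\la b,\nabla\chi\ra$ and $\la\tb,\nabla\chi\ra$ are at most $-c|\nabla\chi|$. In particular $\tY_t(N)\subset N$ for $t\ge0$.
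\item[c)] Let $\Gamma_t(z)=\int_0^t\gamma(\tY_sz)ds$. There are $T>0$ and $\rho\in(0,1)$ such that $\|D\tY_T(z)\|<e^{\rho\Gamma_T(z)}$.
\end{description}
\end{proposition}

\begin{proof}
\emph{Step 1: $u_0$ is $C^2$.} Put $E_t=e^{-c_*t}J_t(y)$. Assumption \ref{ass}.3 and the cocycle property of $J$ give, for $0\le v\le s\le t$,
\begin{equation}\label{cocycle}
1+\Lambda_s(y)+\Lambda_{s-v}(Y_vy)\Lambda_v(y)\le CE_t.
\end{equation}
By variation of constants, the second derivative of $Y_s|_M$ is bounded by
\[C\Lambda_s^2+C\int_0^s\Lambda_{s-v}(Y_vy)\Lambda_v^2dv\le C(1+t)E_t^2.\]
Since $\alpha$ and $\lambda$ are $C^2$, the integrand in \eqref{u0} and its first two derivatives are $O((1+t)^2e^{-2c_*t})$. So $P_0=1/u_0$ is $C^2$. Along the flow, $\dot u_0=2\lambda u_0-\alpha$, and therefore
\begin{equation}\label{ric}
\dot P_0=\alpha P_0^2-2\lambda P_0,\qquad\exp\int_0^t(\alpha P_0-\lambda)(Y_sy)ds=J_t(y)\frac{P_0(Y_ty)}{P_0(y)}.
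\end{equation}

\emph{Step 2: rescaling the adjoint variable.} For $x\neq0$, write the covector $p$ as
\[p=-xP\,dx-x^2Q\,dy,\qquad P\in\R,\quad Q\in T_y^*M,\]
and let $h(x,y,P,Q)=x^{-2}H(z,p)$. The function $\la b,\nabla x\ra/x$ is $C^2$, and $H-\la b,p\ra$ vanishes to second order at $p=0$. Hence $h$ extends to $x=0$ as a $C^2$ function, with
\[h(0,y,P,Q)=\tfrac12\alpha P^2-\lambda P-\la Q,b\ra.\]
In a chart of $M$, Hamilton's equations $\dot z=H_p$, $\dot p=-H_z$ become
\begin{equation}\label{blow}
\dot x=-xh_P,\quad\dot y=-h_Q,\quad\dot P=2h+xh_x-2\la Q,h_Q\ra,\quad\dot Q=h_y+2h_PQ.
\end{equation}
This vector field is $C^1$ across $x=0$. Substitute $x=r\xi$. As $r\to0$, it converges in $C^1$ on compact sets to
\begin{equation}\label{limit}
\begin{gathered}
\dot\xi=(\lambda-\alpha P)\xi,\qquad\dot y=b(y),\qquad\dot P=\alpha P^2-2\lambda P,\\
\dot Q=2(\alpha P-\lambda)Q-(Db)^\top Q+\tfrac12P^2d\alpha-Pd\lambda,
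\end{gathered}
\end{equation}
where $b$ stands for its restriction to $M$.

\emph{Step 3: an invariant graph.} By \eqref{ric} and its differential, \eqref{limit} is tangent to the $C^1$ manifold
\[\mathcal S=\{P=P_0(y),\ Q=\tfrac12dP_0(y),\ P_0\xi^2+\chi\le2\}.\]
On $\mathcal S$ the quantity $|\xi|\sqrt{P_0}$ decays at rate $\alpha P_0/2$, and $\chi$ decreases strictly where it is positive. So the field points strictly inward along $\partial\mathcal S$.

By \eqref{cocycle} and \eqref{ric}, $\|A_t\|\le C(1+t)E_t$. The normal variations satisfy
\[\delta\dot P=2(\alpha P_0-\lambda)\delta P,\qquad\delta\dot Q=2(\alpha P_0-\lambda)\delta Q-(Db)^\top\delta Q+O(\delta P).\]
Solving backward and using \eqref{ric}, we find
\[\|(A_t^\perp)^{-1}\|\le CJ_t^{-2}\Big(1+\Lambda_t+\int_0^t\Lambda_sds\Big)\le C(1+t)E_tJ_t^{-2}.\]
The product of the two bounds is $O((1+t)^2e^{-2c_*t})$, so Theorem \ref{t:fen} applies. For a small fixed $r$, we obtain $C^1$ functions $P,Q$ on $\mathcal D=\{P_0x^2/r^2+\chi\le3/2\}$, uniformly close to $P_0$ and $\frac12dP_0$, to whose graph \eqref{blow} is tangent.

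Let $p(z)$ be the corresponding covector, and let $\tb=H_p(z,p(z))$. Since $\tb=b+O(x)$, the inequalities in b) hold if $r$ is small. Also $|x|\sqrt{P_0}$ still decays exponentially along $\tb$. Thus $\mathcal D$ is positively invariant, and $p(\tY_tz)\to0$. As $H$ is conserved, $H(z,p(z))=0$. On $M$ we have $P=P_0$, because $u_0(Y_ty)$ is the only bounded solution of $\dot u=2\lambda u-\alpha$ on $[0,\infty)$.

\emph{Step 4: the function $U$.} Let $j_t(z)=x(z)/x(\tY_tz)=\exp\int_0^th_P$. This cocycle is continuous on $\mathcal D$, and comparable to $J_t$ on $M$. At points of $M$, the matrix $D\tY_t$ is block triangular, with diagonal blocks $DY_t|_{TM}$ and $1/j_t$. Variation of constants gives $\|D\tY_t\|\le Ce^{-c_*t}j_t$ there. So for some $t_1$ we have $\|D\tY_{t_1}\|\le j_{t_1}/2$ near $M$. All orbits approach $M$ uniformly, hence
\begin{equation}\label{DY}
\|D\tY_t(z)\|\le Ce^{-ct}j_t(z),\qquad z\in\mathcal D,\ t\ge0.
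\end{equation}

Let $U(z)$ be the action of $(\tY_tz)_{t\ge0}$, which is finite by \eqref{Lp}. By the first variation formula, the differential of the action over $[0,t]$ is $p(\tY_tz)D\tY_t(z)-p(z)$. Since $|p|\le C|x|$, the first term tends to $0$ uniformly, by \eqref{DY}. Thus $dU=-p$, and $U=0$ on $M$.

It follows that $u=2U/x^2=2\int_0^1sP(sx,y)ds$ is positive and $C^1$. The function $\varphi=x\sqrt u$ has derivatives $\partial_x\varphi=P/\sqrt u$ and $\partial_y\varphi=xQ/\sqrt u$, so it is $C^2$.

From $H(z,-\nabla U)=0$ we get $-\la\tb,\nabla U\ra=L(z,\tb)$. By \eqref{Lp} this equals $\gamma\varphi^2$, where
\[\gamma=\int_0^1s\la\nabla\varphi,H_{pp}(z,-s\nabla U)\nabla\varphi\ra ds.\]
Taylor's formula for $H$ gives the same expression for $\la b,\nabla U\ra/\varphi^2$, with the weight $1-s$ instead of $s$. This proves a). Finally $\varphi(\tY_tz)=e^{-\Gamma_t}\varphi(z)$, so $j_t$ is comparable to $e^{\Gamma_t}$. By \eqref{DY}, $\|D\tY_T\|\le e^{\Gamma_T}/2$ for some $T$, and c) holds for $\rho$ close to $1$.
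\end{proof}

We fix $r_0$ so small that $\bar N\cap\A=\emptyset$, that $\chi=0$ on $\mathcal V\cap\bar N$, and that
\begin{equation}\label{trace}
\tr\big(H_{pp}(z,p)\nabla^2U\big)\ge c\quad\text{and}\quad|\nabla U|\le1\qquad\text{for }z\in\bar N,\ |p|\le1.
\end{equation}
This is possible because $\nabla^2U=\nabla\varphi\nabla\varphi^\top+\varphi\nabla^2\varphi$. We also set
\[\eta=(1-\rho)/6,\qquad R=\inf\{t\ge0:X_t\notin N\}.\]
By \eqref{fenchel}, every path in $N$ satisfies
\begin{equation}\label{calib}
\int_s^tL(\psi,\dot\psi)\ge U(\psi_s)-U(\psi_t),\quad\text{with equality iff }\dot\psi=\tb(\psi).
\end{equation}
So $U$ is the cost of reaching $M$ within $N$. For $w\in N\cap O$ and $0<u\le U(w)$, let $\Psi_w[u]$ be the point of $(\tY_tw)_{t\ge0}$ where $U=u$. For $u>U(w)$ put $\Psi_w[u]=w$. If $\Phi$ is the flow of $\tb/\gamma$, then
\begin{equation}\label{Psi}
\Psi_w[U(w)e^{-2s}]=\Phi_s(w),\qquad s\ge0.
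\end{equation}

Extend $U$ from a neighborhood of $\bar N$ to a $C^2$ function with compact support. Let $g_\eps=-e^{U/\eps}\LL e^{-U/\eps}$, and let $\QQ_w$ be the law whose density process with respect to $\PP_w$ is the martingale
\[\exp\Big(\frac{U(w)-U(X_t)}\eps+\int_0^tg_\eps(X_s)ds\Big).\]

\begin{lemma}\label{l:tilt}
On $\bar N$, the function $g_\eps$ is positive, converges uniformly to a continuous function $g$, and satisfies $|g_\eps-\gamma|\le C(|\varphi|+\eps)$. For $w\in N\cap O$ and bounded $\mathcal F_\tau$-measurable $F\ge0$,
\begin{equation}\label{com}
\EE_w[F;\tau<R]=(1+O(\eps))\,e^{-U(w)/\eps}\,\EE^\QQ_w\Big[Fe^{-\int_0^\tau g_\eps(X_s)ds};\tau<R\Big].
\end{equation}
In particular $\PP_w(\tau<R)\le2e^{-U(w)/\eps}$. Under $\QQ_w$, up to time $R$,
\begin{align}
dX_t&=\big(\tb(X_t)+O(\eps)\big)dt+\sqrt\eps\,dm_t,\label{sde1}\\
d\varphi(X_t)&=\big(-\gamma\varphi(X_t)+O(\eps)\big)dt+\sqrt\eps\,dm'_t.\label{sde2}
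\end{align}
The martingales $m,m'$ have jumps $O(\sqrt\eps)$ and brackets with bounded derivatives, and
\[d\la m'\ra_t=\big(2\gamma(X_t)+O(|\varphi(X_t)|+\eps)\big)dt.\]
\end{lemma}

\begin{proof}
By \eqref{gen}, $g_\eps\to g=\frac12\tr(H_{pp}(z,-\nabla U)\nabla^2U)$, which is positive by \eqref{trace}. Also $g=\gamma+O(\varphi)$. In case (D), $g_\eps=g$. In case (P), the bound on $g_\eps-\gamma$ follows from
\[U(z+\eps h_j)-U(z)=\eps\la\nabla U,h_j\ra+\tfrac12\eps^2\la\nabla\varphi,h_j\ra^2+O(\eps^2|\varphi|+\eps^3).\]
Formula \eqref{com} holds because $U(X_\tau)=O(\eps^2)$ on $\{\tau<R\}$. Under $\QQ_w$ the drift of (D) becomes $b-a\nabla U$, and the $j$-th rate of (P) is multiplied by $e^{-(U(z+\eps h_j)-U(z))/\eps}$. The remaining assertions follow from It\^o's formula.
\end{proof}

For any martingale $m$ starting from $0$, with bounded jumps and a bracket with bounded derivative, the Burkholder--Rosenthal and Markov inequalities show that
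\begin{equation}\label{tail}
\Big\{\sup_{t\le C\ell}|m_t|>\eps^{-\eta'}\Big\}\ \text{ has probability }O(\eps^2),\ \text{ for every }\eta'>0.
\end{equation}

\section{Preliminary lemmas}\label{s:lem}

The first lemma is a quantitative form of the fact that the adjoint variable does not vanish.

\begin{lemma}\label{l:min}
Let $s<\bV$. Every $z$ with $V(z)\le s$ is the endpoint of a solution $(\psi_t,p_t)_{t\le0}$ of Hamilton's equations such that $H=0$ and $V(\psi_t)=\int_{-\infty}^tL(\psi,\dot\psi)$. With constants depending only on $s$:
\begin{description}
\item[a)] $|p_0|^2$ and $\dist(z,\A)^2$ both lie between $cV(z)$ and $CV(z)$;
\item[b)] $V(z+h)\le V(z)+\la p_0,h\ra+C|h|^2$ for $|h|\le c$;
\item[c)] $V(\psi_t)\le e^{ct}V(z)$ for $t\le0$.
\end{description}
\end{lemma}

\begin{proof}
Take a minimizing sequence for $V(z)$, and extend each path to $(-\infty,0]$ by following the flow in $\A$. These paths stay in a compact sublevel set of $V$. By Tonelli's compactness theorem, a subsequence converges locally uniformly to a path $\psi$ of action at most $V(z)$. By \eqref{lyap}, $\psi$ comes arbitrarily close to $\A$ at arbitrarily negative times. Hence $V(\psi_t)\le\int_{-\infty}^tL$. Since also $V(z)\le V(\psi_t)+\int_t^0L$, both inequalities are equalities.

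So each piece of $\psi$ minimizes the action between its endpoints, the duration being free. As $L$ is autonomous, $\psi$ is locally Lipschitz \cite{CV}. It therefore solves Hamilton's equations, with $H=0$. In particular $p_t$ is bounded, and
\[c|p_t|^2\le L(\psi_t,\dot\psi_t)\le C|p_t|^2,\qquad|\dot\psi_t-b(\psi_t)|\le C|p_t|,\qquad|\dot p_t|\le C|p_t|.\]
The last bound holds because $H_z(z,0)=0$. Comparison with the path $\psi_t+(1+t)_+h$ gives b).

A path of unit duration at $C^1$ distance $\epsilon_1$ from an orbit of $b$ has action $O(\epsilon_1^2)$. Hence $V(z)\le C\dist(z,\A)^2$. Next, choose $t_1$ such that $Y_{t_1}$ divides the distance to $\A$ by at least $2$ on $\{V\le s\}$. By Gronwall's lemma,
\[\dist(\psi_t,\A)\le\tfrac12\dist(\psi_{t-t_1},\A)+C\int_{t-t_1}^t|p|.\]
Iterating and using the Cauchy--Schwarz inequality, we get
\[\dist(z,\A)^2\le C\int_{-\infty}^0e^{ct}|p_t|^2dt\le CV(z).\]
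It follows also that $V(z)\le C\int_{-t_2}^0|p|^2+Ce^{-ct_2}V(z)$ for every $t_2>0$. If $t_2$ is large, $V(z)$ is thus comparable to $\int_{-t_2}^0|p|^2$. This integral is comparable to $|p_0|^2$, since $|\dot p|\le C|p|$. We have proved a). The same argument at time $t$ gives $\frac d{dt}V(\psi_t)\ge cV(\psi_t)$, and c) follows.
\end{proof}

\begin{lemma}\label{l:opt}
We have $V+U\ge\bV$ on $N\cap O$. For $0<\delta<r_0^2/2$, the set
\[\mathcal M_\delta=\{w\in N\cap O:\ U(w)=\delta,\ V(w)=\bV-\delta\}\]
is compact and nonempty. Each of its points lies on an optimal trajectory which follows $\tb$ from that point on. Conversely, every optimal trajectory follows $\tb$ from some point of $\mathcal M_\delta$ on.
\end{lemma}

\begin{proof}
For $w\in N\cap O$, we have $V(\tY_tw)\le V(w)+U(w)$. Since $\tY_tw$ leaves every compact subset of $O$, the first claim follows.

Take $z_n\in O$ converging to a point of $M$, with $V(z_n)\to\bV$, and paths from $\A$ to $z_n$ with action $\bV+o(1)$. They stay in $\mathcal V$, and $\chi=0$ on $\mathcal V\cap\bar N$. So their last entrance into $N\cap\{U<\delta\}$ occurs at a point $w_n$ with $U(w_n)=\delta$. By \eqref{calib}, $V(w_n)+\delta\le\bV+o(1)$. Any limit of the $w_n$ belongs to $\mathcal M_\delta$, which is a closed subset of $\mathcal V$.

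If $w\in\mathcal M_\delta$, the path of Lemma \ref{l:min} followed by $(\tY_tw)_{t\ge0}$ is optimal. Conversely, let $w$ be the last entrance point of an optimal trajectory. The action before $w$ is at least $V(w)\ge\bV-\delta$, and the action after $w$ is at least $\delta$. Both must be equalities, and we conclude by \eqref{calib}.
\end{proof}

Thus an optimal trajectory $\psi$ exists. For small $u$, the point $\psi[u]$ of the introduction is $\Psi_w[u]$, with $w$ as in the lemma. Its definition for large $u$ will play no role. If $\psi$ is unique, then $\mathcal M_\delta=\{\psi[\delta]\}$.

For an integer $k\ge1$, to be chosen large, put
\[\A_\eps=\{V\le2k\eps\},\qquad F_\eps=(2k+V/\eps)^{-k}e^{V/\eps}.\]
Note that $F_\eps$ is an increasing function of $V$.

\begin{lemma}\label{l:super}
Let $s<\bV$ and let $k$ be large enough. Then $F_\eps(X_t)-C\int_0^t\mathbf 1_{\A_\eps}(X_v)dv$, stopped when $V(X)$ first reaches $[s,\infty)$, is a supermartingale.
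\end{lemma}

\begin{proof}
Write $F_\eps=e^{G(V)/\eps}$, with $G(v)=v-k\eps\log(2k+v/\eps)$. Fix $z$ with $V(z)\le s$, and let $\hat V(z+h)$ be the right side of Lemma \ref{l:min} b). The smooth function $\hat F=e^{G(\hat V)/\eps}$ lies above $F_\eps$ near $z$, and equals it at $z$.

Within distance $C\eps$ of $z$, Lemma \ref{l:min} a) gives $|\nabla\hat V|^2\le C(\hat V+\eps)$. Hence
\[G''(\hat V)|\nabla\hat V|^2\le\frac{Ck(1+\hat V/\eps)}{(2k+\hat V/\eps)^2}\le C.\]
So the first two derivatives of $G(\hat V)$ are bounded there, independently of $k$. Its gradient at $z$ is $(1-\kappa)p_0$, where $\kappa=k/(2k+V(z)/\eps)\le1/2$. Since $H(z,0)=H(z,p_0)=0$, strict convexity gives
\[H(z,(1-\kappa)p_0)\le-c\kappa|p_0|^2\le-c\kappa V(z).\]
By \eqref{gen}, with $c,C$ independent of $k$,
\[\frac{\LL\hat F(z)}{\hat F(z)}\le C-ck\,\frac{V(z)/\eps}{2k+V(z)/\eps}.\]
For large $k$ this is negative outside $\A_\eps$. So $\LL\hat F(z)\le C\mathbf 1_{\A_\eps}(z)$, where $C$ now depends on $k$.

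In case (P) we have $\LL F_\eps(z)\le\LL\hat F(z)$, and we are done. In case (D), extend $F_\eps$ from a neighborhood of $\{V\le s\}$ to a bounded continuous function, and let $\mathsf P_t$ be the semigroup. For fixed $\eps$, comparison with $\hat F$ gives
\[(\mathsf P_tF_\eps-F_\eps)/t\le C\mathbf 1_{\A_\eps}+o(1)\qquad(t\to0),\]
uniformly on $\{V\le s\}$. The left side is the generator applied to $t^{-1}\int_0^t\mathsf P_vF_\eps\,dv$. Apply Dynkin's formula to this function and let $t\to0$.
\end{proof}

\begin{lemma}\label{l:lower}
For each $k$ there is $C$ such that, with $T_\eps=C\ell$,
\[\inf_{z\in\A_\eps}\PP_z(\tau<T_\eps)\ge\exp\big(-\bV/\eps-C\eps^{-\eta/2}\big).\]
\end{lemma}

\begin{proof}
We first build a path $\zeta$ from $z$. Let $\psi$ be an optimal trajectory constructed as in Lemma \ref{l:opt}. By Lemma \ref{l:min} a), both $z$ and the point of $\psi$ where $V=\eps$ are within $C\sqrt\eps$ of $\A$. Join them through $\A$, in bounded time and with action $O(\eps)$. Then follow $\psi$ up to $\psi[\eps]$. This takes a time $O(\ell)$, by Lemma \ref{l:min} c) and Proposition \ref{p:U} a). Finally, staying close to an orbit in $M$, go in unit time to a point with $x=-\eps^{1/2-\eta/4}$.

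The path $\zeta$ has bounded speed, duration $t_*\le C\ell$, and action at most $\bV+C\eps^{1-\eta/2}$. Let $t'$ be the first time at which $|X-\zeta|>\eps^{1/2-\eta/8}$. On the event $\mathcal B=\{t'>t_*\}$ we have $\tau\le t_*$.

Up to time $t'\wedge t_*$, give $X$ the drift $u_t=\dot\zeta_t-(X_t-\zeta_t)$. With $p_t=L_u(X_t,u_t)$, this means adding $ap_t$ to the drift of (D), or multiplying the rates of (P) by $e^{\la p_t,h_j\ra}$. The new law $\PP'$ has relative entropy
\[\mathcal H=\eps^{-1}\EE'\int_0^{t'\wedge t_*}L(X_t,u_t)dt\]
with respect to $\PP_z$. Let $\sqrt\eps\,m$ be the martingale part of $X$ under $\PP'$, stopped at $t'\wedge t_*$. Up to that time, $X_t-\zeta_t$ equals
\[D_t=\sqrt\eps\int_0^te^{-(t-s)}dm_s.\]
We have $\EE'D_t=0$, $\EE'|D_t|^2\le C\eps$ and $|D_t|\le2\sqrt\eps\sup|m|$. So $\PP'(\mathcal B^c)=O(\eps^2)$ by \eqref{tail}, and $\EE'[D_t;t<t']=O(\eps)$ by the Cauchy--Schwarz inequality. Expanding $L$ to second order at $(\zeta_t,\dot\zeta_t)$ now gives
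\[\mathcal H\le\bV/\eps+C\eps^{-\eta/2}+Ct_*.\]
The entropy inequality $\PP'(\mathcal B)\log(1/\PP_z(\mathcal B))\le\mathcal H+\log2$ finishes the proof.
\end{proof}

The next lemma shows that a failed attempt to exit is followed by a return to $\A_\eps$. From now on $z_0\in O$ is the initial point of the process.

\begin{lemma}\label{l:return}
There are $c_0>0$ and a compact set $K\subset O$, containing $z_0$ and $\mathcal V\setminus N$, with the following property for all large $k$. Let $\tau'\le\tau$ be the exit time from $K\cup(N\cap O)$, and let $\theta_0$ be the hitting time of $\A_\eps$. Then
\begin{align*}
\PP_w(\tau'<\theta_0)&\le e^{-c_0/\eps}\quad\text{for }w\in\{z_0\}\cup(\mathcal V\setminus N),\\
\PP_w(R\le\tau,\ \tau'<\theta_0)&\le e^{-c_0/\eps}\quad\text{for }w\in\mathcal V\cap N\cap O.
\end{align*}
\end{lemma}

\begin{proof}
Exit times from bounded sets are a.s.\ finite, since the noise is nondegenerate. Let $q=\kappa(\chi-AU)$. By Proposition \ref{p:U}, on $N$,
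\[H(z,\nabla q)\le-c\kappa(|\nabla\chi|+A\varphi^2)+C\kappa^2(|\nabla\chi|^2+A^2\varphi^2).\]
Take $A$ large, and then $\kappa$ small. The right side is then nonpositive, and the trace term in \eqref{gen} is negative by \eqref{trace}. So $e^{q(X)/\eps}$ is a supermartingale up to time $R$.

If $w\in\mathcal V\cap N\cap O$, then $q(w)\le0$, hence $\PP_w(q(X_R)\ge\kappa/2)\le e^{-\kappa/(2\eps)}$. Suppose instead that $q(X_R)<\kappa/2$ and $R\le\tau$. Either $|\varphi(X_R)|\ge r_0$ or $\chi(X_R)\ge1$, and in both cases $|\varphi(X_R)|\ge\min(r_0,A^{-1/2})$. Since $\varphi(X_R)\ge-C\eps$, the point $X_R$ lies in a fixed compact set $K_1\subset O$.

Choose $w_1$ such that $\{W\le w_1\}$ contains $K_1$, $z_0$ and $\mathcal V\setminus N$. Let $K=\{W\le w_1+1\}$. It remains to prove the first bound for all $w\in\{W\le w_1\}$. By \eqref{lyap} and \eqref{gen}, for a small $\kappa'$, the process $e^{\kappa'W(X)/\eps}$ is a supermartingale while $X$ is in $K\cap\{V>\bV/4\}$. So $X$ reaches $\{V\le\bV/4\}$ before leaving $K$, except with probability $e^{-\kappa'/\eps}$. From there, by Lemma \ref{l:super}, it reaches $\A_\eps$ before $\{V\ge\bV/2\}$, except with probability $Ce^{-\bV/(4\eps)}$.
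\end{proof}

We now compute the exit law of a successful attempt.

\begin{lemma}\label{l:local}
Let $K_0\subset N\cap O$ be compact, and let $f$ be bounded and continuous. Uniformly over $w\in K_0$ and $|w'-w|\le\eps^{1/2-\eta}$,
\[\EE_{w'}[f(X_\tau)\mid\tau<R]-\EE f\big(\Psi_w[\eps\ee]\big)\longrightarrow0.\]
\end{lemma}

\begin{proof}
It suffices to consider a sequence along which $w\to\bar w\in K_0$. We abbreviate $\tY_t=\tY_t(w)$ and $\Gamma_t=\Gamma_t(w)$. These orbits stay in a compact subset of $N$. Define $t_\eps=O(\ell)$ by $\Gamma_{t_\eps}=(\frac12+\eta)\ell$. We work under $\QQ_{w'}$.

\emph{Step 1: the process follows $\tY$.} Let $\mathcal B=\{\sup_{t\le t_\eps\wedge R}|m_t|\le\eps^{-\eta}\}$. Its complement has probability $O(\eps^2)$, by \eqref{tail}. Put $e_i=|X_{iT}-\tY_{iT}|$. On $\mathcal B$, as long as $e_i$ is small, \eqref{sde1} and Gronwall's lemma show that $X$ stays within $C\eps^{1/2-\eta}$ of the $\tb$-orbit of $X_{iT}$ during $[iT,(i+1)T\wedge t_\eps]$. By Proposition \ref{p:U} c),
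\[e_{i+1}\le e^{\rho(\Gamma_{(i+1)T}-\Gamma_{iT})}e_i+C\eps^{1/2-\eta}.\]
By induction, $e_i\le C\ell\,\eps^{1/2-\eta-\rho(1/2+\eta)}$ for $iT\le t_\eps$. Our choice of $\eta$ makes this exponent larger than $\eta$. So on $\mathcal B$,
\begin{equation}\label{shadow}
R>t_\eps\qquad\text{and}\qquad\sup_{t\le t_\eps}|X_t-\tY_t|<\eps^\eta.
\end{equation}

\emph{Step 2: the hitting time.} Let $t'$ be the minimum of $t_\eps$ and the first time at which $|X-\tY|\ge\eps^\eta$. For $t\le t'$, we have $\Gamma^X_t:=\int_0^t\gamma(X_s)ds=\Gamma_t+O(\ell\eps^\eta)$. By \eqref{sde2},
\[e^{\Gamma^X_t}\varphi(X_t)=\varphi(w)+Z_t+O(\eps^{1/2-\eta}),\qquad Z_t=\sqrt\eps\int_0^{t\wedge t'}e^{\Gamma^X_s}dm'_s.\]
Since $|\varphi(X_t)|\le C(e^{-\Gamma_t}+\eps^\eta)$, we also have
\[\la Z\ra_t=(1+o(1))\eps e^{2\Gamma_t}+O(\eps e^{\Gamma_t}),\qquad t\le t'.\]
The jumps of $Z$ are $O(\eps^{1/2-\eta})$. Use the deterministic clock $s(t)=\eps e^{2\Gamma_t}$, which runs from $\eps$ to $\eps^{-2\eta}$ on $[0,t_\eps]$. In this clock $Z$ converges in law to a standard Brownian motion, by the martingale central limit theorem \cite[Theorem 7.1.4]{EK}.

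Before $R$, the time $\tau$ is the first time at which $\varphi(X)\le0$. So $s(\tau)$ converges in law to the Brownian hitting time of $-\varphi(\bar w)$. The latter is distributed as $\varphi(\bar w)^2/\mathbf n^2$, with $\mathbf n$ standard normal. Consequently
\begin{equation}\label{half}
\frac{U(\tY_\tau)}\eps=\frac{\varphi(w)^2}{2s(\tau)}\Longrightarrow\frac{\mathbf n^2}2.
\end{equation}
On $\mathcal B'=\mathcal B\cap\{\tau\le t_\eps\}$ we have $|Z_\tau|\ge\varphi(w)/2$. Doob's inequality therefore gives $\QQ_{w'}(\mathcal B',\,s(\tau)\le s)\le Cs$ for all $s>0$. Hence the variables $s(\tau)^{-1/2}\mathbf 1_{\mathcal B'}$ are uniformly integrable.

\emph{Step 3: removing the tilt.} Consider the weight
\[\Xi=\eps^{-1/2}e^{-\int_0^\tau g_\eps(X_s)ds}\,\mathbf 1_{\{\tau<R\}}.\]
As $g_\eps>0$, the contribution of $\mathcal B^c$ to its expectation is $O(\eps^{3/2})$. On $\mathcal B$, we have $|g_\eps-\gamma|(X_t)\le C(e^{-\Gamma_t}+\eps^\eta)$ for $t\le t_\eps$. So $\Xi\le C\eps^\eta$ on $\mathcal B\setminus\mathcal B'$.

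On $\mathcal B'$, the product $\Xi\,s(\tau)^{1/2}$ is bounded. Since $\tau\to\infty$ in probability, this product converges in probability to the positive constant
\[\exp\Big(-\int_0^\infty(g-\gamma)(\tY_t\bar w)dt\Big).\]
By \eqref{com}, passing from $\QQ_{w'}$ to $\PP_{w'}(\,\cdot\mid\tau<R)$ thus reweights the limit in \eqref{half} by a factor proportional to $|\mathbf n|$. After this reweighting, $|\mathbf n|$ has density $ve^{-v^2/2}$, so $\mathbf n^2/2$ is standard exponential.

We have shown that under the conditioned law, $\ee_\eps=U(\tY_\tau)/\eps$ converges in law to $\ee$, and $\mathcal B'$ has probability tending to $1$. On $\mathcal B'$, \eqref{shadow} gives $|X_\tau-\Psi_w[\eps\ee_\eps]|\le\eps^\eta$. By \eqref{Psi}, $\Psi_w[u]$ is a Lipschitz function of $\log u$, uniformly in $w$. The lemma follows.
\end{proof}

\section{Main result on the law of the exit point}\label{s:main}

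Near $M$, the quantity $V(z)+U(z)-\bV$ is the extra cost of an exit through $z$. We shall ask that it grow quadratically away from the optimal trajectory.

\begin{definition}\label{d:nd}
An optimal trajectory $\psi$ is nondegenerate if, for every large $t$, there is $c>0$ such that
\[V(z)+U(z)-\bV\ge c\dist(z,\psi(\R))^2\quad\text{for all $z$ near }\psi_t.\]
\end{definition}

Fix $0<\delta<\min(c_0,\bV/2,r_0^2/2)$. Then fix $k$ large enough for Lemma \ref{l:return}, and for Lemma \ref{l:super} with $s=\bV-\delta$. Let $S$ be the first time at which $V(X)\ge\bV-\delta$. The overshoot of $V$ at that time is at most $C_1\eps$ for some $C_1$. Define
\[D_\eps=\{w\in N\cap O:\ 0\le V(w)-\bV+\delta\le C_1\eps,\ U(w)\le\delta+\eps^{1-\eta}\}.\]
By Lemma \ref{l:opt}, these sets lie in a fixed compact subset of $N\cap O$ and shrink to $\mathcal M_\delta$.

\begin{lemma}\label{l:red}
There are probability measures $\pi_\eps$ on $D_\eps$ such that, for bounded measurable $f$,
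\[\EE_{z_0}f(X_\tau)=\int\EE_w[f(X_\tau)\mid\tau<R]\,\pi_\eps(dw)+o(1).\]
\end{lemma}

\begin{proof}
An excursion starts from a point $z\in\A_\eps$ and ends at
\[\theta=\inf\{t\ge S\wedge T_\eps:X_t\in\A_\eps\}.\]
Let $\mathcal E=\{\tau'<\theta\}$. Let $\mathcal G\subset\mathcal E$ be the event that $S<\theta$, that $X_S\in D_\eps$, and that after $S$ the process leaves $O$ before it leaves $N$. All bounds below are uniform in $z$.

Before $S\wedge\theta$, the process spends a time at most $T_\eps$ in $\A_\eps$. So Lemma \ref{l:super} gives
\begin{equation}\label{attempt}
\PP_z(S<\theta)\le\eps^{-C}e^{-(\bV-\delta)/\eps}.
\end{equation}
On $\mathcal E\setminus\mathcal G$ we have $S<\theta$ and $X_S\in\mathcal V\cap O$. After $S$, either one of the events of Lemma \ref{l:return} occurs, or the process leaves $O$ before $N$, starting from a point where $U>\delta+\eps^{1-\eta}$. By the strong Markov property, Lemma \ref{l:tilt} and $\delta<c_0$,
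\[\PP_z(\mathcal E\setminus\mathcal G)\le3\eps^{-C}\exp(-\bV/\eps-\eps^{-\eta}).\]

Next, $\tau'<T_\eps$ implies $S<\theta$. By the strong Markov property at $\theta$, the probability of $\{\theta<\tau'<T_\eps\}$ is therefore at most the square of the bound \eqref{attempt}. Since $2(\bV-\delta)>\bV$, Lemma \ref{l:lower} yields
\[\PP_z(\mathcal E)\ge\tfrac12\exp(-\bV/\eps-C\eps^{-\eta/2}).\]
Hence $\PP_z(\mathcal E\setminus\mathcal G)=o(1)\,\PP_z(\mathcal E)$.

Now start from $z_0$. By Lemma \ref{l:return}, $\theta_0<\tau'$ with probability tending to $1$. After $\theta_0$, consider the successive excursions, up to the first one in which $\mathcal E$ occurs. There is such an excursion a.s., because $\inf_z\PP_z(\mathcal E)>0$. Summing the last estimate over the excursions, we see that $\mathcal G$ occurs in the final one with probability tending to $1$. In that case $\tau'=\tau$.

Let $\pi_\eps$ be the law of the point $X_S$ of the final excursion, conditionally on this event. The strong Markov property at the time $S$ of each excursion gives the formula.
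\end{proof}

\begin{theorem}\label{t:main}
Let $X$ solve {\rm(D)} or {\rm(P)}, and let Assumption \ref{ass} hold. Let $z_0\in O$, let $f$ be bounded and continuous, and let $\ee$ be standard exponential.
\begin{description}
\item[a)] There are probability measures $\pi_\eps$ on $D_\eps$, independent of $f$, such that
\[\EE_{z_0}f(X_\tau)-\int\EE f\big(\Psi_w[\eps\ee]\big)\,\pi_\eps(dw)\longrightarrow0.\]
\item[b)] If the optimal trajectory $\psi$ is unique and nondegenerate, then
\[\EE_{z_0}f(X_\tau)-\EE f\big(\psi[\eps\ee]\big)\longrightarrow0.\]
\end{description}
\end{theorem}

\begin{proof}
Part a) follows from Lemma \ref{l:red} and from Lemma \ref{l:local} with $w'=w$.

For b), take $\delta$ so small that the inequality of Definition \ref{d:nd} holds near $\psi[\delta]$. The sets $D_\eps$ shrink to this point, and $V+U-\bV\le2\eps^{1-\eta}$ on $D_\eps$. So for each $w'\in D_\eps$ there is $w\in\psi(\R)$ with
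\[|w'-w|\le C\eps^{(1-\eta)/2}\le\eps^{1/2-\eta}.\]
We have $V(w)\to\bV-\delta$. By Lemma \ref{l:opt} with a slightly larger $\delta$, the trajectory $\psi$ follows $\tb$ from $w$ on. Thus $\Psi_w[u]=\psi[u]$ for $u\le\delta/2$. Lemmas \ref{l:red} and \ref{l:local} now give b).
\end{proof}

Let $\Omega\subset M$ be the $\omega$-limit set of $\psi$. It is compact and invariant. On it, $\Phi$ is the flow of $b/\gamma$, where $\gamma=\alpha/(2u_0)$ is given by \eqref{u0}. For $y\in\Omega$, let
\[\nu_y=\text{the law of }\Phi_{-\frac12\log\ee}(y).\]
Recall that $-\log\ee$ is a standard Gumbel variable.

\begin{corollary}\label{c:main}
Assume that the optimal trajectory is unique and nondegenerate.
\begin{description}
\item[a)] The map $y\mapsto\nu_y$ is a homeomorphism from $\Omega$ onto the set of weak limit points of $\mu_\eps$ as $\eps\to0$. If $\mu_{\eps_n}\to\nu_y$, then $\mu_{\eps_ne^{-2s}}\to\nu_{\Phi_sy}$ for all $s\in\R$.
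\item[b)] The exit law converges if and only if $\psi_t$ converges to an equilibrium.
\item[c)] If the flow $Y$ has only one invariant probability measure $\mathfrak m$ on $\Omega$, then
\[\frac1{\log(1/\eps)}\int_\eps^1\mu_v\,\frac{dv}v\longrightarrow\frac{\gamma\,\mathfrak m}{\int\gamma\,d\mathfrak m}.\]
\end{description}
\end{corollary}

\begin{proof}
Suppose that $\psi[\eps_n]\to y$. By \eqref{Psi}, $\psi[\eps_ne^{-2s}]\to\Phi_sy$ for every real $s$. Theorem \ref{t:main} then gives $\mu_{\eps_n}\to\nu_y$. The limit points of $\psi[\eps]$ are exactly the points of $\Omega$, and $y\mapsto\nu_y$ is continuous. So a) follows once this map is shown to be injective.

The measure $\nu_y$ is carried by the orbit of $y$, and thus determines that orbit. If the orbit is not closed, distinct points on it give distinct translates of a law on $\R$. If it is periodic, they give distinct rotations of a law on a circle. Indeed, the first Fourier coefficient of that law is a value of Euler's Gamma function, so it is not zero. This proves a). Part b) follows, since an invariant point is an equilibrium.

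For c), substitute $v=e^{-2s}$. By Theorem \ref{t:main}, the average is asymptotic to the time average of the curve $s\mapsto\psi[e^{-2s}]$, because a fixed random shift does not affect long time averages. Every limit of these averages is a $\Phi$-invariant probability measure on $\Omega$. The only such measure is the normalization of $\gamma\mathfrak m$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Uniqueness and nondegeneracy}

For diffusions, the hypothesis of Theorem \ref{t:main} b) can always be achieved by an arbitrarily small smooth change of the noise.

\begin{proposition}\label{p:dense}
In case {\rm(D)}, let $\psi$ be any optimal trajectory. There is a smooth $f\ge0$, with compact support in $O$, such that the following holds for every $s>0$. With the diffusion matrix $a/(1+sf)$, Assumption \ref{ass} is satisfied, and $\psi$ is the unique optimal trajectory and is nondegenerate.
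\end{proposition}

\begin{proof}
Let $w=\psi[\delta]=\psi_{t_0}$. The part of $\psi$ where $V$ is close to $\bV-\delta$ is a short smooth arc through $w$. So we can choose $f$, supported near $\mathcal M_\delta$, which vanishes on $\psi$, is positive on $\mathcal M_\delta\setminus\{w\}$, and equals $\dist(\cdot,\psi(\R))^2$ near $w$.

The new Lagrangian is $(1+sf)L$. The new quasipotential $V_s$ is at least $V$, and the action of $\psi$ is unchanged. So $\bV$ is unchanged, and Assumption \ref{ass} still holds. Close to $M$ we can keep the same function $U$.

A new optimal trajectory is also an old one, and $fL=0$ along it. It crosses $\mathcal M_\delta$ with $L>0$, hence at $w$. From there on it coincides with $\psi$. Both solve Hamilton's equations, so they coincide at all times.

Now let $t$ be large. For $z$ near $\psi_t$, let $\zeta:(-\infty,t]\to O$ be a minimizer for $V_s(z)$. As $z\to\psi_t$, $\zeta$ converges to $\psi$ locally uniformly, because any limit, continued by $\psi$, is optimal. Choose $t_1>t_0$ close to $t_0$. We have $V_s+U\ge\bV$ at $\zeta_{t_0}$, and
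\[L(z,u)+\la\nabla U,u\ra=\tfrac12\la u-\tb,a^{-1}(u-\tb)\ra.\]
Therefore
\[\Delta:=V_s(z)+U(z)-\bV\ge c\int_{t_0}^t|\dot\zeta-\tb(\zeta)|^2+s\int_{t_0}^{t_1}\dist(\zeta,\psi(\R))^2L(\zeta,\dot\zeta).\]
By \eqref{calib}, $\int_{t_0}^{t_1}L(\zeta,\dot\zeta)\ge c$. So at some time in $[t_0,t_1]$, $\zeta$ is within $C\sqrt\Delta$ of the arc of $\psi$ near $w$. Gronwall's lemma and the first integral then give $\dist(z,\psi(\R))\le C\sqrt\Delta$.
\end{proof}

\subsection{Periodic orbits}

Let $\mathcal C\subset\partial O$ be a hyperbolic periodic orbit with a single unstable multiplier $e^\Theta>1$. Let $M$ be a compact trapping neighborhood of $\mathcal C$ in its stable manifold. Condition 3 of Assumption \ref{ass} is then automatic, since $\Lambda_t$ is bounded. We assume the other conditions.

By \eqref{ric}, the integral of $\gamma$ over one period is $\Theta$. Define a phase $\vartheta:\mathcal C\to\R/\Theta\mathbb Z$ by $d\vartheta=\gamma\,dt$, and extend it continuously to a neighborhood of $\mathcal C$. Nondegeneracy is not needed here.

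\begin{corollary}\label{c:per}
If the optimal trajectory is unique, then $\dist(X_\tau,\mathcal C)\to0$ in probability, and for some constant $\vartheta_0$,
\[\vartheta(X_\tau)-\tfrac12\log(1/\eps)\Longrightarrow\vartheta_0-\tfrac12\log\ee\pmod\Theta.\]
The limit has density $\sum_{i\in\mathbb Z}\mathfrak g(\vartheta-\vartheta_0+i\Theta)$, where $\mathfrak g(s)=2\exp(-2s-e^{-2s})$.
\end{corollary}

\begin{proof}
For the $C^1$ field $\tb/\gamma$, the orbit $\mathcal C$ is hyperbolic and attracts all of $N$. It therefore has an asymptotic phase: $\vartheta(\Phi_sw)-s$ converges locally uniformly to a continuous function $\vartheta_\infty(w)$. Apply Theorem \ref{t:main} a) and \eqref{Psi}. Since $D_\eps$ shrinks to $\psi[\delta]$, we obtain the result with $\vartheta_0=\vartheta_\infty(\psi[\delta])+\frac12\log\delta$.
\end{proof}

For planar diffusions this is the cycling law of \cite{Day94,BG}. The corollary extends it to every dimension and to population processes. For instance, Assumption \ref{ass} holds for a planar epidemic model whose hyperbolic endemic equilibrium has a basin bounded by a hyperbolic repelling cycle, provided the jumps positively span the plane and the rates are smooth and positive near $\bar O$.

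\subsection{Tori and chaotic sets}

Suppose that $M$ is attracted to an invariant torus on which the flow is conjugate to a minimal linear flow. Then $\Omega$ is the whole torus. Under the hypothesis of Corollary \ref{c:main}, the limit laws form a torus, and their logarithmic averages converge.

In fact any asymptotic behavior of a flow on a sphere can be reproduced by an exit law.

\begin{proposition}\label{p:real}
Let $v$ be a smooth vector field on the unit sphere of $\R^d$, and let $e_0$ be a point of the sphere. There is a diffusion {\rm(D)} for which $O$ is the unit ball, $b=v$ on $\partial O$, the hypotheses of Corollary \ref{c:main} hold, and $\Omega$ is the $\omega$-limit set of $e_0$.
\end{proposition}

\begin{proof}
Write $z=re$ with $|e|=1$. Let $F(r)$ be smooth, with $F=r^2/2$ near $0$, $F'>0$ on $(0,1)$, and $F'=\lambda(1-r)$ near $1$, for a constant $\lambda$. Let $\kappa(r)\ge0$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Near the closed ball, put
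\[b(z)=-\nabla F+\kappa(r)\,r\,v(e),\qquad a=\mathrm{Id}.\]
The basin of the origin is the open ball, and $J_t=e^{\lambda t}$. So Assumption \ref{ass} holds with $M=\partial O$ if $\lambda$ is large.

We have $L(z,u)=2\la\nabla F,u\ra+\frac12|u-b-2\nabla F|^2$. Hence $V=2F$, and every orbit of $b+2\nabla F$ in the punctured ball is optimal. Take the one which leaves the origin in the direction $e_0$. Its angular part runs along the forward $v$-orbit of $e_0$. Apply Proposition \ref{p:dense} to this trajectory.
\end{proof}

In this example $\gamma=\lambda$ on the sphere. The exit point is asymptotically the position of the $v$-orbit of $e_0$ at time $(2\lambda)^{-1}\log(1/(\eps\ee))$, up to a constant shift. For $d\ge4$ we may take a dense orbit of a suspended horseshoe. The limit laws then form a copy of that chaotic set, on which rescaling $\eps$ acts as the chaotic flow. If we take instead an orbit whose time averages diverge, then even the logarithmic averages of $\mu_\eps$ have no limit.

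\subsection{The exit law generically has no limit}

We equip the smooth positive definite matrix fields on a closed ball containing $\bar O$ with the $C^\infty$ topology. They form a Baire space.

\begin{proposition}
In case {\rm(D)}, let $O$ be bounded, let conditions 1--3 of Assumption \ref{ass} hold with $M=\partial O$, and suppose that $b$ has no zero on $\partial O$. Then for a residual set of diffusion matrices $a$, the exit law from $z_0$ does not converge as $\eps\to0$.
\end{proposition}

\begin{proof}
Let $\mathsf d$ be the bounded Lipschitz distance between probability measures. Here $\nu_y$ is defined for every $y\in M$. By \eqref{u0}, the quantity
\[\omega(a)=\min_{y\in M}\max_{0\le s\le1}\mathsf d(\nu_y,\nu_{\Phi_sy})\]
is continuous in $a$. It is positive, by the injectivity shown in the proof of Corollary \ref{c:main}. For fixed $\eps$, the exit law of an elliptic diffusion from a $C^2$ domain depends continuously on $a$. So the sets
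\[\mathcal U_i=\{a:\ \mathsf d(\mu_\eps,\mu_{\eps'})>\omega(a)/2\ \text{ for some }\eps,\eps'<1/i\}\]
are open. By Corollary \ref{c:main} a), they contain every $a$ with a unique nondegenerate optimal trajectory. They are therefore dense, by Proposition \ref{p:dense}. For $a\in\bigcap_i\mathcal U_i$, the exit law does not converge.
\end{proof}

\end{document}
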